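\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\nn}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

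\title{\bf Global Approximate Controllability for the Plasma--Vacuum Problem of Ideal Magneto-hydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An ideal incompressible plasma with a free surface is separated by vacuum from the wall of a three-dimensional vessel. The only control is the normal component of the vacuum magnetic field on an arbitrarily small piece of the wall. We prove that, for any smooth initial data and on any time interval, the plasma can be kept smooth and made to follow any prescribed incompressible motion with arbitrary accuracy. We also determine the closure of the set of reachable shapes, magnetic fields, and velocities. With surface tension, the results hold for plasmas of any genus. Without surface tension, they hold within the class of configurations allowed by the classical non-collinearity condition.
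\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^3$ be a smooth, bounded, connected vessel. A plasma occupies a moving domain $D_t\Subset\Omega$ with smooth connected boundary $\Sigma_t$, and $W_t=\Omega\setminus\overline{D_t}$ is a vacuum. The velocity $u$, the magnetic field $B$, the total pressure $p$, and the vacuum magnetic field $\cH$ obey the plasma--vacuum equations of ideal magneto-hydrodynamics (MHD):
\begin{subequations}\label{eq:mhd}
\begin{align}
\partial_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla p&=0 &&\text{in }D_t,\\
\partial_tB+u\cdot\nabla B-B\cdot\nabla u=0,\qquad \Div u=\Div B&=0 &&\text{in }D_t,\\
\curl\cH=0,\qquad\Div\cH&=0 &&\text{in }W_t,\\
p=\tfrac12|\cH|^2+\sigma\kappa,\qquad B\cdot\nn=\cH\cdot\nn&=0 &&\text{on }\Sigma_t,\\
\cH\cdot\nn&=h &&\text{on }\partial\Omega .
\end{align}
\end{subequations}
The surface $\Sigma_t$ moves with $u$. Here $\nn$ is the outward normal of $D_t$ or of $\Omega$, $\kappa=\Div_{\Sigma_t}\nn$ is the mean curvature, and $\sigma\ge0$ is the surface tension. As usual, the magnetic fluxes trapped by the perfect conductors are constant in time; the precise condition is \eqref{eq:flux} below. We include in the notion of a solution the stability condition
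\begin{equation}\label{eq:stab}
\sigma>0\qquad\text{or}\qquad B\times\cH\neq0\ \text{ everywhere on }\Sigma_t .
\end{equation}
The plasma--vacuum model is the basic one of magnetic confinement \cite{BFKK}. For the role of \eqref{eq:stab} in the local existence theory, see \cite{Tr,SWZ,LX}.

\subsection{Main results and comments}

Fix an arbitrarily small coordinate disc $\Gamma\subset\partial\Omega$, and set
\[
\cC=\Big\{h\in C_c^\infty(\Gamma):\int_\Gamma h=0\Big\}.
\]
A \emph{control} is a piecewise constant function of time with values in $\cC$. Fix also the initial domain $D=D_0$, with boundary $\Sigma$, and divergence-free fields $u_0,B_0\in C^\infty(\overline D)$ with $B_0\cdot\nn=0$. The data and the trapped fluxes may be arbitrarily large.

We describe a solution by its flow map $X(t)\colon\overline D\to\Omega$ and by $V=\partial_tX$. The pair $(X,V)$ is required to be continuous in time, and smooth on each closed interval of constancy of the control. It determines the shape, the velocity, and the magnetic field through
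\begin{equation}\label{eq:euler}
D_X=X(D),\qquad u=V\circ X^{-1},\qquad B=(B_0\cdot\nabla X)\circ X^{-1}.
\end{equation}
Call a volume-preserving embedding $X\colon\overline D\to\Omega$ isotopic to the inclusion $\id$ \emph{stable} if \eqref{eq:stab} holds on $X(\Sigma)$ for at least one $h\in\cC$. This is no restriction when $\sigma>0$. We assume that $\id$ is stable, since otherwise there are no solutions. Let $\cX$ be the set of embeddings which are joined to $\id$ by a smooth path of stable embeddings. We call its elements \emph{configurations}. A \emph{state} is a pair $(X,V)$ such that $X\in\cX$ and $V\circ X^{-1}$ is smooth and divergence-free. Unless we say otherwise, convergence and boundedness refer to $C^\infty(\overline D)$.

Every solution stays in $\cX$. There is a second constraint, which is the magnetic form of Kelvin's theorem. Write $\alpha\equiv\alpha'$ if two vector fields on $\overline D$ differ by a gradient. For a state $(X,V)$ and a symmetric matrix field $G$, put
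\[
\alpha(X,V)=DX^{T}V,\qquad \cL(G)=\curl(GB_0)\times B_0 .
\]
As we recall in Section~\ref{ss:setup}, every solution satisfies
\begin{equation}\label{eq:kelvin}
\alpha(X(t),V(t))\equiv u_0+\cL\Big(\int_0^tDX^TDX\,d\tau\Big).
\end{equation}
Our first theorem says that, up to arbitrarily small errors, there are no other constraints.

\begin{theorem}\label{th:main}
Let $\sigma\ge0$ and $T>0$, and let $Y\colon[0,T]\to\cX$ be any smooth path with $Y(0)=\id$. Let $(Y(T),V_1)$ be any state such that
\begin{equation}\label{eq:target}
\alpha(Y(T),V_1)\equiv u_0+\cL\Big(\int_0^TDY^TDY\,dt\Big).
\end{equation}
Then there are controls $h_n$ for which the solutions $(X_n,V_n)$ of \eqref{eq:mhd}--\eqref{eq:stab} with data $(D,u_0,B_0)$ exist on all of $[0,T]$, are unique, and satisfy
\[
X_n\to Y\quad\text{in }C([0,T];C^\infty(\overline D)),\qquad V_n(T)\to V_1\quad\text{in }C^\infty(\overline D).
\]
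\end{theorem}

Velocities satisfying \eqref{eq:target} always exist. Thus, by \eqref{eq:euler}, the shape of the plasma and its interior magnetic field can be made to follow any prescribed frozen-in deformation within $\cX$. The choice $Y\equiv\id$ shows that the control can prevent blow-up, self-intersection of the surface, and contact with the wall for any prescribed time.

The second theorem identifies the reachable states. We call $(X_1,V_1)$ \emph{approximately reachable} if there are controlled solutions and times $T_n>0$ with $X_n(T_n)\to X_1$ in $C^\infty(\overline D)$ and
\[
V_n(T_n)\to V_1\quad\text{in }C^\infty(\overline D)\text{ if }\sigma>0,\qquad\text{in }L^2(D)\text{ if }\sigma=0 .
\]
Closures of sets of states are taken in this topology. For $T\ge0$, let
\[
\cR_T=\big\{\text{states }(X,V):\ \alpha(X,V)\equiv u_0+\cL(G)\text{ for some smooth symmetric }G\ge T\,\Id\big\}.
\]

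\begin{theorem}\label{th:reach}
Let $\sigma\geq0$.
\begin{enumerate}
\item A state is approximately reachable if and only if it belongs to the closure of $\cR_0$. In that case one can take $T_n\to0$.
\item For every $T>0$, every state in $\cR_T$ is approximately reachable with $T_n=T$.
\item Suppose that $B_0$ has no zeros and is a magnetostatic equilibrium, that is, $\curl B_0\times B_0\equiv0$. Then, for every $T>0$, the states which are approximately reachable with $T_n=T$ form the closure of
\[
\big\{\text{states }(X,V):\ \alpha(X,V)\equiv u_0+\curl a\times B_0\text{ for some smooth vector field }a\big\}.
\]
\end{enumerate}
\end{theorem}

The last set consists of the states known as isomagnetovortical, or dynamically accessible, from the initial one \cite{VMI,Mo}.

When $\sigma=0$, Lemma~\ref{lem:runge} below gives a criterion for stability which does not involve $\Gamma$ or the fluxes. An embedding is stable if and only if some curl-free field in the vacuum has a tangential part on the free surface which is nowhere parallel to $B$. For example, let $D_X$ be any solid torus of revolution on whose boundary the toroidal component of $B$ does not vanish. The field of a circular current inside $D_X$, corrected by a gradient, has a poloidal tangential part without zeros, so $X$ is stable. The theorems therefore apply to tokamak plasmas of arbitrary cross-section and to their three-dimensional perturbations.

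Boundary control of ideal fluids begins with the theorems of Coron \cite{Co} and Glass \cite{Gl} on the Euler equations. For ideal MHD, Rissel and Wang \cite{RW} treated a channel with the help of an extra force in the induction equation. Kukavica, Novack, and Vicol \cite{KNV} removed this force for fields with zero flux, and asked about other domains and higher dimensions. Such extensions were obtained by Rissel \cite{Ri} and by Kukavica and O\.za\'nski \cite{KO}. These are exact controllability results in a fixed domain, and they work by flushing the plasma and its field out through a permeable wall. De Nitti, Rissel, and Xu \cite{DRX} recently proved approximate controllability in a periodic box by a force in the induction equation. In \eqref{eq:mhd} none of these mechanisms is available. The plasma cannot be replaced and no force is applied inside it. The control is felt only through the nonnegative pressure $\frac12|\cH|^2$ on a free surface, at a positive distance from $\Gamma$.

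Glass and Horsin \cite{GH} approximately prescribed the image of a material surface in a three-dimensional Euler flow, using inflow through the wall and a time short enough to exclude blow-up. For free surfaces, Alazard, Baldi, and Han-Kwan \cite{ABH} controlled small water waves by a pressure applied directly to the surface. Shaping by external magnetic fields has been studied for equilibria \cite{HP,CDG}, and through equilibrium-based models in tokamak engineering \cite{Wai}. We know of no earlier controllability theorem for the nonlinear evolution problem \eqref{eq:mhd}.

Theorem~\ref{th:main} has no exact version, for the reason pointed out in \cite{GH}: if $u_0=B_0=0$, then $u$ is harmonic and $X(t)$ is real analytic in $D$. Our controls are large and oscillate rapidly, and we do not estimate their size. The velocity $V_n$ need not be close to $\partial_tY$.

\subsection{Simplifications and setup}\label{ss:setup}

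\emph{The vacuum field.} Choose smooth curl-free fields $\zeta_i$ on $\overline{W_0}$ which represent a basis of the first cohomology group of $W_0$. Since $\Gamma$ is a disc, we may take them to vanish near $\overline\Gamma$. An embedding $X$ isotopic to $\id$ extends to a diffeomorphism of $\overline\Omega$ equal to the identity near $\partial\Omega$. Push the $\zeta_i$ forward as $1$-forms to $W_X=\Omega\setminus\overline{D_X}$, keeping the same notation. Faraday's law, together with the vanishing of the comoving tangential electric field on $\Sigma_X=X(\Sigma)$ and on $\partial\Omega\setminus\Gamma$, gives the condition that we impose:
\begin{equation}\label{eq:flux}
\int_{W_X}\cH\cdot\zeta_i=\Phi_i ,
\end{equation}
where the $\Phi_i$ are given constants. We call these integrals the \emph{fluxes} of $\cH$. They do not depend on the extension of $X$. Indeed, the first homology of a domain in $\R^3$ is generated by loops on its boundary. Hence two choices of $\zeta_i$ differ by $\nabla\chi$ with $\chi$ constant on $\Gamma$, and $\int\cH\cdot\nabla\chi=\int_\Gamma h\chi=0$.

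By a \emph{Neumann field} we mean a curl-free and divergence-free field on $W_X$ tangent to $\partial W_X$. These fields form a finite-dimensional space on which the fluxes are coordinates. Thus $\cH$ is uniquely determined by $X$, $h$, and $\Phi$. We write $\cH=\cH_h+\cH_\Phi$, where $\cH_h$ has zero fluxes and is linear in $h$, and $\cH_\Phi$ is a Neumann field.

\emph{The equation for the flow map.} Let $b=B_0\cdot\nabla$; this operator is tangent to $\Sigma$. For an embedding $X$, volume-preserving or not, and any $V$, define $u,B$ by \eqref{eq:euler} and $p$ by
\begin{equation}\label{eq:p}
-\Delta p=\partial_iu^j\partial_ju^i-\partial_iB^j\partial_jB^i\ \text{ in }D_X,\qquad p=\sigma\kappa+\tfrac12|\cH_h+\cH_\Phi|^2\ \text{ on }\Sigma_X .
\end{equation}
With a prime denoting the time derivative, \eqref{eq:mhd} becomes
\begin{equation}\label{eq:lag}
X'=V,\qquad V'=F(X,V;h):=b^2X-(\nabla p)\circ X .
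\end{equation}
No constraint has to be added. Indeed, \eqref{eq:p} and \eqref{eq:lag} give $(\partial_t^2-b^2)\log\det DX=0$, so incompressibility propagates from the initial data.

An \emph{ideal motion} is a smooth path of states $(X,X')$ such that $X''=b^2X-(\nabla p)\circ X$ for some function $p$, with no boundary condition on $p$. Differentiating $\alpha_i=\partial_iX\cdot X'$ and setting $\beta=DX^TDX\,B_0$, we find
\[
\alpha_i'=b\beta_i+\beta_j\partial_iB_0^j+\partial_i\big(\tfrac12|X'|^2-\tfrac12|bX|^2-p\circ X\big).
\]
For every vector field $\beta$ we have
\begin{equation}\label{eq:cartan}
b\beta+DB_0^T\beta=\curl\beta\times B_0+\nabla(\beta\cdot B_0).
\end{equation}
Hence every ideal motion satisfies
\begin{equation}\label{eq:kelvin:diff}
\alpha'\equiv\cL(DX^TDX),
\end{equation}
which proves \eqref{eq:kelvin}.

\emph{Recovering the velocity.} For a function $\varphi$ on $\Sigma_X$, let $\tilde\varphi$ be its harmonic extension to $D_X$, and put $K_X\varphi=(\nabla\tilde\varphi)\circ X$. We shall use two elementary facts.
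\begin{itemize}
\item[(V1)] Two states $(X,V)$ and $(X,V^+)$ have equivalent $\alpha$ if and only if $V^+=V-K_X\varphi$ for some $\varphi$.
\item[(V2)] For every $X\in\cX$ and every smooth $\alpha$ there is a state with $\alpha(X,V)\equiv\alpha$. If $(X,V)$ is a state, $X_n\to X$, and $\alpha_n\to\alpha(X,V)$, then there are states $(X_n,V_n)\to(X,V)$ with $\alpha(X_n,V_n)\equiv\alpha_n$. When $X_n=X$, the same holds with $L^2$ convergence of $\alpha_n$ and $V_n$.
\end{itemize}
For (V2), make $(DX_n^{-T}\alpha_n)\circ X_n^{-1}$ divergence-free by subtracting the gradient of a function which vanishes on $\Sigma_{X_n}$.

Finally, stability is an open condition. A piecewise smooth path of volume-preserving embeddings which starts in $\cX$ and remains sufficiently $C^2$-close to a compact subset of $\cX$ therefore stays in $\cX$. We use this without comment.

\subsection{Outline}

The proof of Theorem~\ref{th:main} has five steps, carried out in Sections~\ref{ss:one}--\ref{ss:five}.
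\begin{enumerate}
\item We prove an existence and stability result for \eqref{eq:lag} which is uniform for very large controls acting over very short times.
\item We show that magnetic pulses produce the effect of an arbitrary impulsive pressure on the free surface. This uses a Runge theorem and a decomposition into squares which respects \eqref{eq:stab}.
\item We approximate every ideal motion by a rapid succession of pulses.
\item We use fast potential flows and their commutators to move the plasma to any configuration almost instantaneously, with almost no change of $\alpha$ modulo gradients.
\item We alternate short ideal motions with corrections of the configuration, and prove that no derivatives are lost in the process.
\end{enumerate}
In Section~\ref{s:reach} we steer $\alpha$ by twisting the field lines, and obtain Theorem~\ref{th:reach}.

Several ideas are borrowed. The first step uses the Nash--Moser theorem, as Lindblad \cite{Li} did for the free-boundary Euler equations, together with a reduction to the surface in the spirit of \cite{SZ,SWZ,LX}. Enlarging the set of available controls through large pulses and limits is the saturation method of geometric control; see \cite{AS,BP}. The use of polynomial vector fields in the fourth step follows Anders\'en \cite{An}, and the decompositions into squares are modeled on those of Nash \cite{Na}.

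\section{Proof of Theorem~\ref{th:main}}

\subsection{First step: uniform existence near approximate solutions}\label{ss:one}

Fix $h\in\cC$ and $P\in C^\infty([0,T]\times\overline\Omega)$. Let $\eps\in(0,1]$, let $\mu$ be a finite sum of positive point masses in $(0,T)$, and put $\nu=dt+\mu$. We consider
\begin{equation}\label{eq:scaled}
X'=\eps V,\qquad V'=F_\eps(X,V)-K_XP(t)\,\mu,\qquad F_\eps(X,V)=\eps F(X,V;\eps^{-1/2}h).
\end{equation}
Such equations are understood as identities between measures in time, and terms with no measure displayed are multiplied by $dt$. For $\mu=0$, this is \eqref{eq:lag} with the control $\eps^{-1/2}h$, written in the time variable $t/\eps$. For $\eps=1$, it is \eqref{eq:lag} with impulsive pressures at the atoms of $\mu$. Note that
\begin{equation}\label{eq:Feps}
F_\eps=\eps F_*(X,V)-K_X\big(\tfrac12|\cH^\eps|^2\big),\qquad \cH^\eps=\cH_h+\eps^{1/2}\cH_\Phi,
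\end{equation}
where $F_*$ does not depend on $\eps$.

\begin{proposition}[Existence near approximate solutions]\label{prop:stab}
Let $\bar X\colon[0,T]\to\cX$ be smooth, let $\eps_n\to\eps_*\in[0,1]$, and let the measures $\mu_n$ have bounded total mass. If $\sigma=0$, assume that $B\times\cH^{\eps_*}\ne0$ on the free surface along $\bar X$. Suppose that $\tilde X_n\to\bar X$ and $\tilde V_n$ is bounded, both uniformly in time, and that
\[
\tilde X_n'=\eps_n\tilde V_n,\qquad \tilde V_n'=F_{\eps_n}(\tilde X_n,\tilde V_n)-K_{\tilde X_n}P\,\mu_n+\rho_n\nu_n,
\]
where $\rho_n\to0$ uniformly in time. Then, for large $n$, the system \eqref{eq:scaled} with parameters $\eps_n,\mu_n$ has a unique solution $(X_n,V_n)$ on $[0,T]$, smooth in space, with the same initial value as $(\tilde X_n,\tilde V_n)$. Moreover, $(X_n-\tilde X_n,V_n-\tilde V_n)\to0$ uniformly in time.
\end{proposition}

We first set up some notation. Functions on $D_X$, $\Sigma_X$, and $W_X$ are pulled back to the initial domains, and time derivatives are taken after the pullback. In the vacuum we use a fixed extension of $\bar X(t)$ plus a linear extension of $X-\bar X(t)$. The symbols $\nabla$, $\Delta$, $\Delta_\Sigma$, and $\nn$ refer to the moving domain. The norm $\|\cdot\|_s$ is that of $H^s$ for functions on the surface, and that of $H^{s+1/2}$ for functions on a three-dimensional domain. Fix a sufficiently large $r$, and let
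\[
M_s=1+\sup_t\big(\|X\|_{s+r}+\|V\|_{s+r}+\|dV/d\nu\|_{s+r}\big).
\]
We consider pairs with $X'=\eps V$ for which $M_2$ is bounded and $\sup_t\|X-\bar X\|_r$ and $|\eps-\eps_*|$ are small. All constants are uniform over these pairs and over $\eps$ and $\mu$.

A linear operator $L$ depending on such a pair has \emph{order} $m\ge0$ if
\[
\|Lv\|_s\lesssim_s\|v\|_{s+m}+M_{s+m}\|v\|_1\qquad\text{for all }s\ge1 .
\]
For $a,\delta>0$ and $c\ge0$, interpolation gives
\begin{equation}\label{eq:interp}
M_{1+a}M_{1+c}\lesssim M_{1+a+c},\qquad M_{1+a}\|v\|_{1+c}\le\delta\|v\|_{1+a+c}+C_\delta M_{1+a+c}\|v\|_1 .
\end{equation}
Hence orders add under composition, with no increase of $r$.

Let $\gamma\xi=\xi\cdot\nn$ be the normal trace. Let $E\eta=\nabla\phi$, where $\Delta\phi$ is constant in $D_X$ and $\partial_\nn\phi=\eta$. Let $N$ be the Dirichlet-to-Neumann operator of $D_X$, and set
\[
A=-N\Delta_\Sigma,\qquad\Lambda=1+A .
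\]
Then $\gamma E=\Id$ and $K_X=EN$. By the standard elliptic estimates and Moser's product inequality, $\gamma$ and $E$ have order $0$, $N$ has order $1$, and $A$ has order $3$.

Taking one or two commutators with $\partial_t$, or with a vector field $Z$ tangent to $\Sigma$, does not increase these orders. To see this, let $\mathcal P$ be the pulled-back Dirichlet or Neumann problem. Then $[Z,\mathcal P]$ has the same interior and boundary orders as $\mathcal P$, and $[Z,\mathcal P^{-1}]=-\mathcal P^{-1}[Z,\mathcal P]\mathcal P^{-1}$. The same computation applies to $\partial_t$. For two time derivatives, the assertion concerns the density with respect to $\nu$.

The operator $\Lambda$ is elliptic with positive principal symbol, so it has index zero. It is injective, as one sees by multiplying $\Lambda v=0$ by $-\Delta_\Sigma v$. Hence it is invertible. The elliptic estimates for $N$ and $\Delta_\Sigma$, combined with \eqref{eq:interp}, give
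\begin{equation}\label{eq:elliptic}
\|v\|_{s+3j}\lesssim\|\Lambda^jv\|_s+M_{s+3j}\|v\|_1,\qquad s\ge1,\quad j=0,1,2,\dots
\end{equation}
Finally, put
\[
Z_1=\eps b,\qquad Z_2=\eps^{1/2}\cH^\eps\cdot\nabla\quad\text{(on the surface)},\qquad\Box=\partial_t^2-Z_1^2 .
\]
The proposition rests on the next two lemmas.

\begin{lemma}[The linearized equation]\label{lem:lin}
The linearization of \eqref{eq:scaled} in the direction $(\eps\xi,\xi')$, with a source $f\nu$, has the form
\begin{equation}\label{eq:lin}
\Box\xi+E\big(\eps^2\sigma A\eta-Z_2^2\eta\big)=\big(R(\xi,\xi',Z_1\xi)+\eps S\eta+f\big)\nu,\qquad\eta=\gamma\xi,
\end{equation}
where $R$ has order $0$ and $S$ has order $1$. At the atoms of $\mu$, the operator $R$ acts only on $\xi$.
\end{lemma}

\begin{lemma}[Uniform linear estimate]\label{lem:est}
If $f\in L^\infty(\nu;H^s)$ for all $s$, then \eqref{eq:lin} has a unique solution, smooth in space, with $\xi(0)=\xi'(0)=0$. For $k=1,4,7,\dots$, it satisfies
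\begin{equation}\label{eq:tame}
\|\xi(t)\|_k+\|\xi'(t)\|_k\lesssim_k\int_{[0,t]}\big(\|f\|_k+M_{k+1}\|f\|_1\big)\,d\nu .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
We use the Nash--Moser theorem in the following form \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. Suppose that a smooth tame map between tame Fr\'echet spaces has an invertible derivative at every point of an open set, and that the family of inverses is continuous and tame. Then the map has a smooth inverse near each point of that set.

To obtain uniformity in $n$, we apply it in the space of sequences $a=(a_n)_{n\ge n_0}$ with the norms
\[
\sup_{n\geq n_0}\|a_n\|_{L^\infty(\nu_n;H^s(D))},\qquad s=0,1,2,\dots,
\]
where $n_0$ is large. Extension and dyadic decomposition in the space variable show that this space is tame. Given $a$, solve $\xi_n''=a_n\nu_n$ with zero initial data. Let $\Psi(a)_n\nu_n$ be the error made by $(\tilde X_n+\eps_n\xi_n,\tilde V_n+\xi_n')$ in the second equation of \eqref{eq:scaled}.

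By \eqref{eq:Feps}, the map $\Psi$ is built from nonlinear differential operators and solution operators of elliptic problems, with bounds independent of $n$. It is therefore smooth and tame near $0$. By Lemmas~\ref{lem:lin} and \ref{lem:est}, its derivative has a tame inverse; here the density of $\xi''$ is estimated from \eqref{eq:lin}. Continuity of the inverse follows from the identity $L_1^{-1}-L_2^{-1}=L_1^{-1}(L_2-L_1)L_2^{-1}$. Thus $\Psi$ is invertible near $0$.

We have $\Psi(0)=(\rho_n)$. Since $\rho_n\to0$, the truncated sequences $(\rho_n\mathbf 1_{n<\ell})$ converge to $\Psi(0)$ as $\ell\to\infty$. For large $\ell$ they have preimages $a^{(\ell)}\to0$. The component $a^{(\ell)}_\ell$ gives the desired exact solution with index $\ell$.

For uniqueness, let $(\eps\xi,\xi')$ be the difference of two smooth solutions which agree at some time. Near that time, $\xi$ solves \eqref{eq:lin} with a quadratic source. By interpolation,
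\[
\|f\|_1\lesssim\|(\xi,\xi')\|_r^2\lesssim\|(\xi,\xi')\|_1\|(\xi,\xi')\|_{2r}.
\]
Then \eqref{eq:tame} with $k=1$ and Gr\"onwall's inequality give $\xi=0$ between atoms. The jump at an atom is determined by $X$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
Let $q$ be the variation of $\eps p$ at a fixed point of space. The variation of $F_\eps$ is
\[
Z_1^2\xi-\nabla q-\eps\,\xi\cdot\nabla\nabla(\eps p),
\]
and $\eps p$ is bounded independently of $\eps$. The variations of $u$ and $B$ at a fixed point are $\xi'-\eps\xi\cdot\nabla u$ and $Z_1\xi-\eps\xi\cdot\nabla B$. By \eqref{eq:p}, $\Delta q$ is a first-order differential expression in $(\xi,\xi',Z_1\xi)$. Hence $\nabla q-EN(q|_{\Sigma_X})$ has order $0$ in these quantities.

Next we vary the boundary condition in \eqref{eq:p}. It holds identically on the surface, so the terms containing the tangential part of $\xi$ cancel. A normal displacement $\eta$ changes $\kappa$ by $-\Delta_\Sigma\eta-|\mathrm{II}|^2\eta$, where $\mathrm{II}$ is the second fundamental form. Therefore
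\begin{equation}\label{eq:q}
q=-\eps^2\sigma\Delta_\Sigma\eta+\eps\,\cH^\eps\cdot\dot\cH+\eps c\,\eta\quad\text{on }\Sigma_X,\qquad c=\partial_\nn\big(\tfrac12|\cH^\eps|^2-\eps p\big)-\eps\sigma|\mathrm{II}|^2 .
\end{equation}
Here $\dot\cH$ is the variation of $\cH^\eps$, at a fixed point, under the normal displacement $\eta$. It is curl-free and divergence-free, it is tangent to $\partial\Omega$, and
\[
\dot\cH\cdot\nn=\Div_\Sigma(\eta\cH^\eps)\ \text{ on }\Sigma_X,\qquad\int_{W_X}\dot\cH\cdot\zeta_i=\int_{\Sigma_X}\eta\,\cH^\eps\cdot\zeta_i .
\]
Thus $\dot\cH$ is the sum of a Neumann field with fluxes $O(\|\eta\|_1)$ and of $\nabla\psi$, where $\psi$ is the harmonic function of mean zero in $W_X$ with these Neumann data. The estimates of order $0$ hold for $\eta\mapsto\psi$.

We claim that, for $s\ge2$, they also hold for $\eta\mapsto N\psi+\partial_\nn\psi$. Let $d$ be the signed distance to $\Sigma_X$. The function $d\,\partial_i\psi$ vanishes on the surface, and its Laplacian involves at most two derivatives of $\psi$. So, near the surface, $d\,\nabla\psi$ is bounded in $H^{s+1/2}$, and $d\,\nabla^2\psi$ is bounded in $H^{s-1/2}$. Let $\psi^*$ be the even reflection of $\psi$ into $D_X$ along the normals, cut off away from the surface. The second-order coefficients of the Laplacian and of its reflection agree at $d=0$. Hence $\Delta\psi^*$ involves only $d\,\nabla^2\psi$, $\nabla\psi$, and $\psi$, and it is bounded in $H^{s-1/2}$. The harmonic extension of $\psi|_{\Sigma_X}$ to $D_X$ therefore differs from $\psi^*$ by a function bounded in $H^{s+3/2}$. The normal derivative of this function is $N\psi+\partial_\nn\psi$. Each of these bounds is of the form $C(\|\eta\|_s+M_s\|\eta\|_1)$, which proves the claim.

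With $Z=\cH^\eps\cdot\nabla$, we now write
\[
NZ\psi=[N,Z]\psi+Z(N\psi+\partial_\nn\psi)-Z\big(\eta\Div_\Sigma\cH^\eps\big)-Z^2\eta .
\]
The first three terms have order $1$ in $\eta$. By \eqref{eq:q}, $Nq$ equals $\eps^2\sigma A\eta-Z_2^2\eta$ plus $\eps$ times an operator of order $1$ applied to $\eta$.

Finally, if $\tilde P$ is the harmonic extension of $P|_{\Sigma_X}$, then the variation of $K_XP$ is
\[
\eps\,\xi\cdot\nabla\nabla\tilde P+\eps EN\big(\eta\,\partial_\nn(P-\tilde P)\big).
\]
These terms have the required form.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:est}]
\emph{Splitting.} Let $\Pi=\Id-E\gamma$, so that $\gamma\Pi=0$ and $\Pi E=0$. We look for $\xi=\Pi w+E\eta$, with no constraint on the vector field $w$ or on the function $\eta$. Define $g$ by
\[
g\nu=\big(R(\xi,\xi',Z_1\xi)+\eps S\eta+f\big)\nu-[\Box,\Pi]w-[\Box,E]\eta .
\]
Since $\Pi+E\gamma=\Id$, the field $\xi$ solves \eqref{eq:lin} provided that
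\begin{equation}\label{eq:split}
\Box w=g\,\nu,\qquad \Box\eta-Z_2^2\eta+\eps^2\sigma A\eta=\gamma g\,\nu .
\end{equation}
We take zero initial data and set
\[
\cN_k=\|(w,w',Z_1w)\|_k+\|(\eta,\eta',Z_1\eta,Z_2\eta)\|_k+\eps\|\eta\|_{k+1}.
\]
The identity $[Z^2,L]=2[Z,L]Z+[Z,[Z,L]]$, for $Z=\partial_t$ or $Z_1$, gives
\begin{equation}\label{eq:g}
\|g\|_k\lesssim\cN_k+\|f\|_k+M_{k+1}\cN_1 .
\end{equation}
At an atom, $g$ involves only $f$ and the continuous quantities $w$ and $\eta$. Thus \eqref{eq:g} holds there with the left limits of $\cN_k$ and $\cN_1$.

The fields $w'\pm Z_1w$ solve transport equations along the fixed field $\mp\eps B_0$, which is tangent to $\Sigma$. Consequently,
\begin{equation}\label{eq:w}
\|(w,w',Z_1w)(t)\|_k\lesssim\int_{[0,t]}\|g\|_k\,d\nu .
\end{equation}

\emph{The surface energy.} Let $(\cdot,\cdot)$ be the $L^2(\Sigma_X)$ inner product, and let $(y,z)_1=(\nabla_\Sigma y,\nabla_\Sigma z)+(y,z)$. For a solution of
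\begin{equation}\label{eq:model}
y''-Z_1^2y-Z_2^2y+\eps^2\sigma Ay=\phi\,\nu,
\end{equation}
define
\[
e(y)=(y,y)_1+(y',y')_1+\sum_{i=1}^2(Z_iy,Z_iy)_1+\eps^2\sigma(N\Delta_\Sigma y,\Delta_\Sigma y).
\]
We have
\begin{equation}\label{eq:coercive}
\eps^2\sigma\|y\|_{5/2}^2+\eps^2\|y\|_2^2\lesssim e(y).
\end{equation}
For $\sigma>0$, this follows from the coercivity of $N$ in $H^{1/2}$ on functions of mean zero. For $\sigma=0$, the fields $B$ and $\cH^\eps$ form a frame of the surface, with uniform bounds. Hence $\eps\nabla_\Sigma y$ is a combination of $Z_1y$ and $\eps^{1/2}Z_2y$ with bounded smooth coefficients, and \eqref{eq:coercive} follows again.

We test \eqref{eq:model} with $y'$ in $(\cdot,\cdot)_1$. Integration by parts gives
\begin{align*}
-(Z_i^2y,y')_1&=(Z_iy,Z_iy')_1+O\big(\|Z_iy\|_1\|y'\|_1\big),\\
(Ay,y')_1&=(N\Delta_\Sigma y,\Delta_\Sigma y')+O\big(\|y\|_2\|y'\|_1\big).
\end{align*}
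The coefficients of $Z_2$ depend on time only through $X$, and $X'=\eps V$. Thus $\|[\partial_t,Z_2]y\|_1\lesssim\eps\|y\|_2$. The time derivatives of the metric and of $N$ contribute $O(e(y)+\eps^2\sigma\|y\|_{5/2}^2)$. By \eqref{eq:coercive}, we obtain $e'\lesssim e+\|\phi\|_1e^{1/2}$ between atoms. At an atom $t$ only $y'$ jumps, and $e^{1/2}$ increases by at most $C\|\phi(t)\|_1\mu(\{t\})$. For zero initial data, it follows that
\begin{equation}\label{eq:y}
e(y)(t)^{1/2}\lesssim\int_{[0,t]}\|\phi\|_1\,d\nu .
\end{equation}

\emph{Higher derivatives.} Let $k=1+3j$ and $y=\Lambda^j\eta$. Since $\Lambda$ commutes with $A$, the function $y$ solves \eqref{eq:model} with
\[
\phi\,\nu=\Lambda^j\gamma g\,\nu+[\partial_t^2-Z_1^2-Z_2^2,\Lambda^j]\eta .
\]
The single and double commutators of $\Lambda^j$ with $\partial_t$, $Z_1$, and $Z_2$ have order $3j$. Therefore
\begin{equation}\label{eq:phi}
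\|\phi\|_1\lesssim\cN_k+\|f\|_k+M_{k+1}(\cN_1+\|f\|_1).
\end{equation}
In the other direction, use \eqref{eq:elliptic}, \eqref{eq:coercive}, and the identity $\Lambda^jZ\eta=Zy-[Z,\Lambda^j]\eta$ for $Z=\partial_t,Z_1,Z_2$. They give
\[
\cN_k\lesssim\|(w,w',Z_1w)\|_k+e(y)^{1/2}+M_{k+1}\cN_1,
\]
where the last term is absent when $j=0$. We combine this with \eqref{eq:g}, \eqref{eq:w}, \eqref{eq:y}, and \eqref{eq:phi}, and apply Gr\"onwall's inequality with respect to $\nu$, whose mass is bounded. The case $j=0$ gives $\cN_1(t)\lesssim\int_{[0,t]}\|f\|_1\,d\nu$. Inserting this into the general case gives \eqref{eq:tame}.

\emph{Existence and uniqueness.} Fix $j\ge1$, and regard $w$ and $y=\Lambda^j\eta$ as the unknowns. Replace the equation for $y$ by its Galerkin projection, with respect to $(\cdot,\cdot)_1$, on a fixed finite-dimensional space of smooth functions. Together with the transport formulas for $w$, this is a linear Volterra system, which is solved by iteration between consecutive atoms. In the argument above the equation for $y$ was tested only with $y'$, so the same bounds hold for the approximations. A weak limit solves \eqref{eq:split}. By the estimate for $k=1$, the limits obtained for different $j$ coincide, and so the solution is smooth in space.

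If $\xi$ solves \eqref{eq:lin} with $f=0$, then $(w,\eta)=(\Pi\xi,\gamma\xi)$ solves a system with the same left sides as \eqref{eq:split}, whose right sides are bounded by $C\cN_1$ in the norm $\|\cdot\|_1$. The estimate for $k=1$ gives $\xi=0$.
\end{proof}

\subsection{Second step: magnetic pulses}\label{ss:two}

Let $U,U^+$ be states and let $\cU\subset\cX$ be open. We write $U\Rightarrow_\cU U^+$ if the following holds. For every sequence of states $U_n\to U$ and every sequence of positive times $\tau_n\to0$, there are, for large $n$, controlled solutions on $[0,\tau_n]$ which start at $U_n$, whose configurations stay in $\cU$, and whose final states converge to $U^+$.

This relation is transitive, as one sees by splitting $\tau_n$ in half. By a diagonal argument, the set of $U^+$ with $U\Rightarrow_\cU U^+$ is closed.

\begin{proposition}[Pulses]\label{prop:pulse}
For every state $(X,V)$, every $\varphi\in C^\infty(\Sigma_X)$, and every neighborhood $\cU$ of $X$, we have $(X,V)\Rightarrow_\cU(X,V-K_X\varphi)$.
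\end{proposition}

We call such a jump a \emph{pulse}. The position of $\Gamma$ enters the argument only through the next lemma.

\begin{lemma}[Runge approximation]\label{lem:runge}
Let $X$ be an embedding isotopic to $\id$, and let $\Xi$ be a smooth curl-free field on $\overline{W_X}$. Then the tangential part of $\Xi$ on $\Sigma_X$ is a limit in $C^\infty(\Sigma_X)$ of fields $\cH_h|_{\Sigma_X}$ with $h\in\cC$.
\end{lemma}

\begin{proof}
For $h\in\cC$, let $\psi_h$ be harmonic in $W_X$, with Neumann data $h$ on $\partial\Omega$ and $0$ on $\Sigma_X$. We claim that the linear map
\[
h\mapsto\big(\psi_h|_{\Sigma_X}\text{ modulo constants},\ \text{the fluxes of }\nabla\psi_h\big)
\]
has dense range. Suppose that a distribution $\mathfrak m$ on $\Sigma_X$ with $\langle\mathfrak m,1\rangle=0$ and a field $\zeta=\sum c_i\zeta_i$ satisfy
\[
\langle\mathfrak m,\psi_h\rangle+\int_{W_X}\nabla\psi_h\cdot\zeta=0\qquad\text{for all }h\in\cC .
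\]
The Neumann problem with distributional data of mean zero is solvable, and the solution determines its data \cite[Chapter~2]{LM}. Let $v_1$ be harmonic in $W_X$, with outward normal derivative $\mathfrak m$ on $\Sigma_X$ and $0$ on $\partial\Omega$. It is smooth up to $\partial\Omega$. Choose $v_2$ so that $\nabla v_2-\zeta$ is a Neumann field.

By Green's formula, $\int_\Gamma h(v_1+v_2)=0$ for all $h\in\cC$. Hence $v_1+v_2$ is constant on $\Gamma$. Near $\Gamma$ we have $\zeta=0$, so this function is harmonic there and has zero normal derivative on $\Gamma$. By unique continuation, it is constant near $\Gamma$. The field $\nabla(v_1+v_2)-\zeta$ is analytic in the connected set $W_X$, and so it vanishes identically. Thus $\zeta$ is a gradient, and all $c_i$ vanish. Then $v_2$ and $v_1$ are constant, and $\mathfrak m=0$. The claim follows from the Hahn--Banach theorem.

Write $\Xi=\nabla\chi+\Theta$, where $\Theta$ is a Neumann field. Choose a sequence of $h$ such that $\psi_h\to\chi$ on $\Sigma_X$ modulo constants, and the fluxes of $\nabla\psi_h$ converge to those of $-\Theta$. Since $\cH_h$ has zero fluxes, the Neumann fields $\cH_h-\nabla\psi_h$ converge to $\Theta$. This proves the lemma.
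\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pulse}]
Fix $X$, and let $\cK\subset C^\infty(\Sigma_X)$ be the set of $\varphi$ for which the assertion holds for all $V$ and $\cU$. This set is closed, and it is invariant under sums and under the addition of constants.

Let $h\in\cC$, and assume that $B\times\cH_h\ne0$ on $\Sigma_X$ if $\sigma=0$. We claim that $\varphi=\frac12|\cH_h|^2$ belongs to $\cK$. Given $(X_n^0,V_n^0)\to(X,V)$ and $\tau_n\to0$, apply the control $\tau_n^{-1/2}h$ on $[0,\tau_n]$. After rescaling time, we obtain \eqref{eq:scaled} on $[0,1]$ with $\eps=\tau_n$ and $\mu=0$. By \eqref{eq:Feps}, the pairs
\[
\tilde V_n(t)=V_n^0-tK_X\varphi,\qquad\tilde X_n(t)=X_n^0+\tau_n\int_0^t\tilde V_n
\]
satisfy the hypotheses of Proposition~\ref{prop:stab} with $\bar X\equiv X$ and $\eps_*=0$. The resulting exact solutions obey \eqref{eq:stab} for large $n$, and the claim follows.

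Let $\mathcal T$ be the space of tangential parts on $\Sigma_X$ of smooth curl-free fields on $\overline{W_X}$. It contains all surface gradients. By Lemma~\ref{lem:runge},
\begin{equation}\label{eq:squares}
|\Xi|^2\in\cK\quad\text{for all }\Xi\in\mathcal T,\quad\text{provided that }\sigma>0\text{ or }B\times\Xi\ne0\text{ everywhere}.
\end{equation}
Thus $\cK$ contains the closed convex cone generated by these squares. It remains to show that this cone contains every positive function.

\emph{The case $\sigma>0$.} For $a\in C^\infty(\Sigma_X)$ and $\lambda>0$, we have
\[
\sum_{i=1}^3\Big(\big|\nabla_\Sigma(\lambda^{-1}a\cos\lambda x_i)\big|^2+\big|\nabla_\Sigma(\lambda^{-1}a\sin\lambda x_i)\big|^2\Big)=2a^2+3\lambda^{-2}|\nabla_\Sigma a|^2 .
\]
It suffices to let $\lambda\to\infty$.

\emph{The case $\sigma=0$.} Gradients have zeros and cannot be used now. Put $B^\perp=\nn\times B$. Since $X$ is stable and $\Sigma_X$ is connected, some $\Xi\in\mathcal T$ satisfies $\Xi\cdot B^\perp>0$. After adding a small combination of the $\zeta_i$ and multiplying by a positive integer, we may assume that $\Xi$ has integer periods. Then $\Xi=\nabla_\Sigma\vartheta$ for a smooth map $\vartheta\colon\Sigma_X\to\R/\Z$.

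Fix a smooth function $a>0$ on $\Sigma_X$ and a nonnegative $\chi\in C_c^\infty(\R)$ with integral $1$. For $c\in\R/\Z$, let $s\in(-\frac12,\frac12]$ represent $\vartheta-c$. For small $\delta>0$, define
\[
\Xi_c=\delta^{-1}\chi(as/\delta)\,\big(a\,\Xi+s\nabla_\Sigma a\big).
\]
If $\chi_1(z)=\int_{-\infty}^z\chi$, then $\chi_1(as/\delta)-s$ is a smooth single-valued function on $\Sigma_X$, and its gradient is $\Xi_c-\Xi$. Hence $\Xi_c\in\mathcal T$. On the support of $\Xi_c$ we have $|s|\lesssim\delta$, so $\Xi_c\cdot B^\perp\ge0$ when $\delta$ is small. Applying \eqref{eq:squares} to $\Xi_c+\lambda\Xi$ and letting $\lambda\downarrow0$, we see that $|\Xi_c|^2$ is in the cone. So is
\[
\delta\int_{\R/\Z}|\Xi_c|^2\,dc=\frac1a\int_\R\chi(z)^2\Big|a\,\Xi+\frac{\delta z}{a}\nabla_\Sigma a\Big|^2dz .
\]
As $\delta\to0$, this converges in $C^\infty$ to $a|\Xi|^2\int\chi^2$. Since $\Xi$ has no zeros and $a>0$ is arbitrary, the proof is complete.
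\end{proof}

\subsection{Third step: following an ideal motion}\label{ss:three}

A smooth path of states $U=(X,V)$ on $[0,T]$ is \emph{shadowed} if the following holds. For all states $U_n\to U(0)$ and all times $T_n\le T$ with $T_n\to T$, there are, for large $n$, controlled solutions on $[0,T_n]$ which start at $U_n$, whose configurations converge uniformly to $X$, and whose final states converge to $U(T)$.

A \emph{chain} is a finite succession of shadowed paths and of jumps $U\Rightarrow_\cU U^+$. Its duration $T>0$ is the total duration of its paths. We can allot the time $1/n$ to each jump and shorten a neighboring path by the same amount. The definitions then give controlled solutions on $[0,T]$ which start at the initial state of the chain and whose final states converge to its final state. Their configurations lie in the corresponding sets $\cU$ during the jumps, and they converge uniformly to those of the chain at all other times. For a pulse, $\cU$ can be taken arbitrarily small. In the same way, a concatenation of shadowed paths is shadowed.

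\begin{proposition}[Shadowing]\label{prop:shadow}
Every ideal motion is shadowed.
\end{proposition}

\begin{proof}
Let $(\bar X,\bar V)$ be an ideal motion on $[0,T]$. By subdividing the interval, we may assume that a single $h\in\cC$ gives \eqref{eq:stab} along $\bar X$. The pressure of the motion and the pressure \eqref{eq:p} solve the same Poisson equation, so their difference is harmonic. Extending this difference to a smooth function $P$ on $[0,T]\times\overline\Omega$, we get
\[
\bar V'=F(\bar X,\bar V;h)-K_{\bar X}P .
\]
Let $\mu_n$ put the mass $T/n$ at each of the times $(i-\frac12)T/n$, $1\le i\le n$. Given $U_n=(X_n^0,V_n^0)\to(\bar X(0),\bar V(0))$, set
\[
\tilde V_n(t)=V_n^0+\int_0^tF(\bar X,\bar V;h)\,d\tau-\int_{[0,t]}K_{\bar X}P\,d\mu_n,\qquad\tilde X_n(t)=X_n^0+\int_0^t\tilde V_n .
\]
By the convergence of Riemann sums, $(\tilde X_n,\tilde V_n)\to(\bar X,\bar V)$ uniformly. The error $\rho_n$ equals $F(\bar X,\bar V;h)-F(\tilde X_n,\tilde V_n;h)$ away from the atoms, and $K_{\tilde X_n}P-K_{\bar X}P$ at the atoms. Both tend to zero uniformly. Proposition~\ref{prop:stab} with $\eps=1$ gives solutions $(X_n,V_n)$ of \eqref{eq:scaled} which start at $U_n$ and converge uniformly to $(\bar X,\bar V)$. They consist of states, because the velocity jumps are divergence-free.

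If $(\bar X,\bar V)$ is itself a solution with the constant control $h$, we may take $P=0$. Then there are no jumps, and we conclude that every solution with a constant control is shadowed.

In general, for fixed $n$, the restriction of $(X_n,V_n)$ to $[0,T_n]$ consists of finitely many solutions with the control $h$, separated by pulses. By the preceding paragraph and Proposition~\ref{prop:pulse}, it is a chain. We can therefore approximate its configurations and its final state within $1/n$ in $C^n$ by a controlled solution on $[0,T_n]$ starting at $U_n$. These solutions have the required properties.
\end{proof}

\subsection{Fourth step: rearranging the plasma}\label{ss:four}

Regard $\overline\Omega$ as a subset of a large flat torus $\T^3$. Since $\Sigma$ is connected, every smooth divergence-free field on $\overline D$ is a curl, and its potential may be chosen linearly and continuously. To extend a divergence-free field from $\overline{D_X}$ to $\T^3$, pull it back to $D$ as a $2$-form, extend its potential with compact support in $\Omega$, and push forward by an extension of $X$. This procedure preserves smooth dependence on time, and it preserves boundedness along convergent sequences of configurations.

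\begin{proposition}[Instantaneous rearrangement]\label{prop:move}
Let $(X,V)$ and $(X^+,V^+)$ be states with $\alpha(X,V)\equiv\alpha(X^+,V^+)$. If $X$ and $X^+$ are joined by a piecewise smooth path in an open set $\cU\subset\cX$, then $(X,V)\Rightarrow_\cU(X^+,V^+)$.
\end{proposition}

\begin{proof}
Write $X\to_\cU X^+$ if the conclusion holds for all velocities with equivalent $\alpha$. By (V2), this relation is transitive and closed in $X^+$. Let $\mathfrak g$ be the set of divergence-free polynomial fields $v$ with the following property: $X\to_\cU e^{sv}\circ X$ whenever $s\in\R$ and the arc of the flow of $v$ from $X$ to $e^{sv}\circ X$ lies in $\cU$.

\emph{The set $\mathfrak g$ contains $\nabla\theta$ for every harmonic polynomial $\theta$.} We may take $s=1$. Let $U_n=(X_n,V_n)\to(X,V)$ and $\tau_n\to0$. Extend the velocity and the magnetic field of $U_n$ to bounded sequences $u_n,B_n$ of divergence-free fields on $\T^3$. Let $\bar u$ be a divergence-free field on $\T^3$ equal to $\nabla\theta$ in $\Omega$.

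Consider the ideal MHD equations on $\T^3$ with the force $\bar u\cdot\nabla\bar u$ in the momentum equation. They have the steady solution $(\bar u,0)$. For the difference $z=(u-\bar u,B)$, the usual energy estimate reads
\[
\frac d{dt}\|z\|_{H^k}\le C_k\big(1+\|z\|_{W^{1,\infty}}\big)\|z\|_{H^k},\qquad k\ge3 .
\]
Hence the solutions with data $(\bar u+\tau_nu_n,\tau_nB_n)$ exist on $[0,1]$ for large $n$, and they converge to $(\bar u,0)$.

In $\Omega$ the force is the gradient of $\frac12|\nabla\theta|^2$. Divide both fields by $\tau_n$, rescale time to $[0,\tau_n]$, and restrict to the particles starting in $D_{X_n}$. We obtain an ideal motion which starts at $(X_n,V_n+\tau_n^{-1}\nabla\theta\circ X_n)$, stays in $\cU$, and ends at a configuration converging to $X^+=e^{\nabla\theta}\circ X$. Its initial state is reached from $U_n$ by a pulse. By \eqref{eq:kelvin:diff}, its final value of $\alpha$ is equivalent to $\alpha(U_n)+O(\tau_n)$. By (V1) and (V2), a second pulse leads to a state which converges to $(X^+,V^+)$. For each large $n$ we thus have a chain of duration $\tau_n$, by Propositions~\ref{prop:pulse} and \ref{prop:shadow}. Approximating it by a controlled solution proves that $X\to_\cU X^+$.

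\emph{The set $\mathfrak g$ is a Lie algebra.} It is invariant under multiplication by scalars. For $v,w\in\mathfrak g$, the classical product formulas express the flows of $v+w$ and of $[v,w]$ as the limits, as $\ell\to\infty$, of
\[
\big(e^{sv/\ell}e^{sw/\ell}\big)^\ell\qquad\text{and}\qquad\big(e^{-\delta w}e^{-\delta v}e^{\delta w}e^{\delta v}\big)^\ell,\quad\delta=(s/\ell)^{1/2}.
\]
For negative $s$, one exchanges $v$ and $w$ in the second formula. The broken arcs converge uniformly to the limiting arc. The convergence holds in $C^\infty(\overline D)$, as one sees by applying the formulas to the induced flows on jets. The broken arcs therefore lie in $\cU$ for large $\ell$. Transitivity and closedness give $v+w\in\mathfrak g$ and $[v,w]\in\mathfrak g$.

\emph{The algebra $\mathfrak g$ contains all divergence-free polynomial fields.} The gradients of harmonic quadratic forms are the linear fields with symmetric trace-free matrices, and these generate $\mathfrak{sl}_3(\R)$. The divergence-free fields which are homogeneous of a given degree $m$ form an irreducible representation of $\mathfrak{sl}_3$ under the Lie bracket. Indeed, this space is the kernel of the contraction $\mathrm{Sym}^m(\R^3)^*\otimes\R^3\to\mathrm{Sym}^{m-1}(\R^3)^*$, whose complexification is irreducible \cite[\S13.2]{FH}. It contains the gradient of a nonzero harmonic polynomial of degree $m+1$, so it is contained in $\mathfrak g$.

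Finally, the velocity of the given path from $X$ to $X^+$ is the curl of a field on $\overline\Omega$ which is smooth in space and piecewise smooth in time. Approximate this potential by fields which are polynomial in space and piecewise constant in time. The corresponding flows converge uniformly to the path. One more use of transitivity and closedness gives $X\to_\cU X^+$.
\end{proof}

\subsection{Fifth step: tracking on an arbitrary time interval}\label{ss:five}

We now let the plasma move for a short time, put it back on the path $Y$, and repeat. Formula \eqref{eq:kelvin} loses two derivatives from $X$ to $\alpha$, so by itself it does not allow us to repeat this up to time $T$. We use it for the low norms only, and bound the highest norm by an energy estimate.

Extend $u_0$, $B_0$, and the velocity $Y'\circ Y^{-1}$ to smooth divergence-free fields on $\T^3$. Call the last extension $v$. We denote its flow again by $Y$, and we set $\bar B(t)=Y(t)_*B_0$. Let $\delta>0$ be such that $T/\delta$ is an integer, and put $t_i=i\delta$. Starting from $(X,u,B)=(\id,u_0,B_0)$, define a process on $\T^3$ as follows.
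\begin{enumerate}
\item On $[t_i,t_{i+1})$, the pair $(u,B)$ solves the unforced ideal MHD equations, and $X'=u\circ X$.
\item At the time $t_{i+1}$, replace $X$ by $Y(t_{i+1})$ and $B$ by $\bar B(t_{i+1})$. Replace $u$ by the unique divergence-free field for which $\alpha=DX^T(u\circ X)$ is unchanged modulo gradients.
\end{enumerate}
As long as the process is defined, $B=X_*B_0$ and \eqref{eq:kelvin} holds on $\T^3$.

\begin{lemma}[No loss of derivatives]\label{lem:reset}
Let $k\ge6$ be an integer. For small $\delta$, the process is defined and smooth in space on $[0,T]$, and $\sup_t\|X-Y\|_{H^k}\le C\delta$, with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
Assume that $\|(u,B)\|_{H^k}\le M$ up to some time. Since $X(t_i)=Y(t_i)$, we have $\|X-Y\|_{H^k}\le C(M)\delta$ up to that time, and this is small if $\delta\le\delta(M)$. In the rest of the proof, the constants are independent of $M$ and $\delta$.

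By \eqref{eq:kelvin}, $\alpha$ is bounded in $H^{k-2}$ modulo gradients. The field $u$ is the Leray projection of $(DX^{-T}\alpha)\circ X^{-1}$, and $B=X_*B_0$. Therefore
\begin{equation}\label{eq:low}
\|(u,B)\|_{W^{1,\infty}}\lesssim\|(u,B)\|_{H^{k-2}}\le C .
\end{equation}
Let $\beta=B-\bar B$ and $\cE=1+\|\nabla^ku\|_{L^2}^2+\|\nabla^k\beta\|_{L^2}^2$. Between the times $t_i$,
\begin{align*}
\partial_tu+u\cdot\nabla u-B\cdot\nabla\beta+\nabla p&=B\cdot\nabla\bar B,\\
\partial_t\beta+u\cdot\nabla\beta-B\cdot\nabla u&=-\partial_t\bar B-u\cdot\nabla\bar B .
\end{align*}
The terms with $k+1$ derivatives of the unknowns cancel in the energy estimate. Since $\bar B$ is a fixed smooth field, the standard commutator inequality and \eqref{eq:low} give $\cE'\le C\cE$.

At $t_{i+1}$ the field $\beta$ is set to zero, which can only decrease $\cE$. The vorticity $\omega=\curl u$ is pushed forward by
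\begin{equation}\label{eq:resetmap}
\big(Y(t_{i+1})\circ Y(t_i)^{-1}\big)\circ\big(X(t_i)\circ X(t_{i+1}^-)^{-1}\big).
\end{equation}
This amounts to solving $\partial_s\omega+w\cdot\nabla\omega=\omega\cdot\nabla w$ for the time $2\delta$, where $w$ is first the time reversal of $u$ and then $v$. By \eqref{eq:low}, both $\nabla w$ and $\omega$ stay bounded in $L^\infty$. Moreover,
\[
\frac d{ds}\|\nabla^{k-1}\omega\|_{L^2}\lesssim\|\nabla w\|_{L^\infty}\|\nabla^{k-1}\omega\|_{L^2}+\|\omega\|_{L^\infty}\|\nabla^kw\|_{L^2}.
\]
For divergence-free fields on $\T^3$, we have the equality $\|\nabla^{k-1}\curl u\|_{L^2}=\|\nabla^ku\|_{L^2}$. It follows that
\[
\cE(t_{i+1})\le(1+C\delta)\sup_{[t_i,t_{i+1})}\cE .
\]
Thus $\cE\le e^{CT}\cE(0)$. Together with \eqref{eq:low}, this bounds $\|(u,B)\|_{H^k}$ by a constant independent of $M$. We choose $M$ larger than this constant, and then $\delta\le\delta(M)$. A smooth solution of the MHD equations on $\T^3$ continues while its $H^k$ norm is bounded, so induction on $i$ and continuity in time complete the proof.
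\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Restrict the process to the particles starting in $\overline D$. For small $\delta$, its pieces are ideal motions, which are shadowed by Proposition~\ref{prop:shadow}. At $t_{i+1}$, the two flows in \eqref{eq:resetmap} join $X(t_{i+1}^-)$ to $Y(t_{i+1})$ within an $H^k$ neighborhood $\cU$ of $Y(t_{i+1})$ of radius $O(\delta)$. Proposition~\ref{prop:move} applies to this jump. The restricted process is therefore a chain of duration $T$.

The chain ends at the configuration $Y(T)$. By \eqref{eq:kelvin}, \eqref{eq:target}, and Lemma~\ref{lem:reset}, its final value of $\alpha$ is equivalent to a field within $O(\delta)$ of $\alpha(Y(T),V_1)$ in $H^{k-2}$. Let $k\to\infty$, and choose $\delta=\delta_k$ so small that all these errors tend to zero. By (V1) and (V2), we can append a pulse to each chain so that the final states converge to $(Y(T),V_1)$. Controlled solutions which approximate these chains closely enough have the properties stated in the theorem. Their uniqueness was shown in the proof of Proposition~\ref{prop:stab}.
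\end{proof}

\section{Proof of Theorem~\ref{th:reach}}\label{s:reach}

In view of Theorem~\ref{th:main}, we need to find out which matrix fields can be approximated by integrals $\int_0^TDY^TDY\,dt$.

Let $(\varrho,\vartheta,z)$ be cylindrical coordinates about any line. Let $f=f(\varrho,z)$ be smooth and supported in a ball centered on the line, away from the line itself. The \emph{twists}
\[
Y_{f,\lambda}\colon(\varrho,\vartheta,z)\mapsto(\varrho,\vartheta+\lambda f,z),\qquad\lambda\in\R,
\]
preserve volume and equal the identity outside the ball. If $\sigma>0$, we require the diameter of the ball to be less than $\dist(D,\partial\Omega)$. If $\sigma=0$, we require the ball to lie in $D$, so that the twists do not change the free surface or the fields on it. In both cases $Y_{f,\lambda}\in\cX$ for all $\lambda$. The pulled-back metric is $d\varrho^2+dz^2+\varrho^2(d\vartheta+\lambda\,df)^2$, and hence
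\begin{equation}\label{eq:twist}
\frac12\sum_\pm DY_{f,\pm\lambda}^TDY_{f,\pm\lambda}=\Id+\lambda^2Q_f,\qquad Q_f=\varrho^2\,\nabla f\otimes\nabla f .
\end{equation}

\begin{lemma}[Decomposition into twists]\label{lem:twist}
Let $G\ge0$ be a smooth symmetric matrix field on $\overline D$, compactly supported in $D$ if $\sigma=0$. Then $G$ is a limit in $C^\infty(\overline D)$ of finite sums of fields $Q_f$.
\end{lemma}

\begin{proof}
Such limits form a closed convex cone $\mathcal Q$. Let $a\ge0$ be smooth and compactly supported in $\R^3$, with support in $D$ if $\sigma=0$. Fix $f$ supported near the origin. For small $\delta$ and $y$ in the support of $a$, the field $\delta^{-3}Q_f((x-y)/\delta)$ comes from an allowed twist. Integrating against $a(y)\,dy$ and letting $\delta\to0$, we find
\[
a\int_{\R^3}Q_f\in\mathcal Q .
\]
Let $\ell$ be the unit direction of the axis. If $f=m^{-1}f_0\sin(mz)$ with $f_0\neq0$, then $\int Q_f$ converges to a positive multiple of $\ell\otimes\ell$ as $m\to\infty$. Thus $a\,\ell\otimes\ell\in\mathcal Q$ for every $\ell$.

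Every positive definite matrix is an interior point of a cone spanned by six linearly independent matrices $\ell_j\otimes\ell_j$. This is clear for one such matrix, and it follows for all others by congruence. Now extend $G$ smoothly, and write it as the limit on $\overline D$ of $\chi(G+\delta\,\Id)$ as $\delta\to0$. Here $\chi\geq0$ is a cutoff supported where $G+\delta\,\Id$ is positive definite. If $\sigma>0$, we take $\chi=1$ on $\overline D$. If $\sigma=0$, we take a fixed $\chi\in C_c^\infty(D)$ equal to $1$ on the support of $G$. A partition of unity writes $\chi(G+\delta\,\Id)$ as a finite sum of fields $a\,\ell\otimes\ell$ of the above kind. Hence $G\in\mathcal Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:reach}]
We begin with the second assertion. Let $\alpha(X_1,V_1)\equiv u_0+\cL(T\,\Id+G)$ with $G\ge0$.

Suppose first that $G=\sum_{j=1}^JQ_{f_j}$. Divide $[0,T]$ into $2J$ equal intervals, and let $Y$ take the values $Y_{f_j,\pm\lambda}$ on them, with $\lambda^2=J/T$. By \eqref{eq:twist},
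\[
\int_0^TDY^TDY\,dt=T\,\Id+G .
\]
Join $\id$, these $2J$ configurations, and $X_1$ by fixed smooth paths in $\cX$, and run through these paths during very short transition times. We obtain smooth paths from $\id$ to $X_1$ whose integrals converge to $T\,\Id+G$. Theorem~\ref{th:main} and (V2) show that $(X_1,V_1)$ is approximately reachable at time $T$. By Lemma~\ref{lem:twist} and (V2), the same is true for every $G\geq0$ if $\sigma>0$, and for every compactly supported $G\geq0$ if $\sigma=0$.

For general $G$ and $\sigma=0$, let $\chi_\delta=\chi(\dist(\cdot,\Sigma)/\delta)$, where $0\le\chi\le1$ is smooth, vanishes near $0$, and equals $1$ on $[1,\infty)$. Put $\beta=GB_0$. By \eqref{eq:cartan},
\[
\cL(\chi_\delta G)\equiv\chi_\delta\big(b\beta+DB_0^T\beta\big)+(b\chi_\delta)\beta .
\]
Since $B_0$ is tangent to $\Sigma$, the function $b\chi_\delta$ is uniformly bounded, and it is supported in a layer of width $\delta$. The right side therefore converges in $L^2$ to $b\beta+DB_0^T\beta\equiv\cL(G)$. The $L^2$ form of (V2) completes the proof of the second assertion.

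For the first assertion, \eqref{eq:kelvin} shows that every solution stays in $\cR_0$. Conversely, replacing $G$ by $G+T\,\Id$ and using (V2), we see that every state in $\cR_0$ is a limit of states in $\cR_T$ as $T\to0$. The second assertion and a diagonal argument give approximate reachability with $T_n\to0$ for every state in the closure of $\cR_0$.

For the third assertion, the displayed set contains $\cR_0$, so it suffices to show that it is contained in $\cR_T$. Given $a$, the symmetric matrix field
\[
G=\frac{a\otimes B_0+B_0\otimes a}{|B_0|^2}-\frac{(a\cdot B_0)\,B_0\otimes B_0}{|B_0|^4}
\]
satisfies $GB_0=a$. Since $\cL(\Id)\equiv0$, we have $\cL(G+C\,\Id)\equiv\curl a\times B_0$ for every constant $C$. For large $C$ we also have $G+C\,\Id\ge T\,\Id$, as required.
\end{proof}

\end{document}
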